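\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\BB}{\mathbb B}
\newcommand{\CM}{\mathcal M}\newcommand{\CI}{\mathcal I}\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}\newcommand{\CO}{\mathcal O}\newcommand{\CG}{\mathcal G}
\newcommand{\CR}{\mathcal R}\newcommand{\CU}{\mathcal U}
\newcommand{\one}{\mathbf 1}\newcommand{\ee}{\mathsf e}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bM}{\mathbf M}

\begin{document}
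\title[Generalized Pythagorean triples]{Partition regularity of the generalized Pythagorean triples $x^2+by^2=z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $ax^2+by^2=cz^2$ is partition regular in all three variables whenever $a=c$ or $b=c$. This settles two of the three cases of the conjectured Rado criterion for such equations, and it includes $x^2+2y^2=z^2$, whose parametrization involves two irreducible forms. It strengthens the theorem of Frantzikinakis, Klurman and Moreira on generalized Pythagorean pairs. The proof is unconditional. Its main step shows that, for any multiplicative action, the relevant double recurrence is governed by quadratic phases.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Partition regularity results}
Let $a,b,c$ be nonzero integers. The equation
\begin{equation}\label{E:abc}
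ax^2+by^2=cz^2
\end{equation}
is \emph{partition regular} if every finite coloring of $\N$ admits a solution with $x,y,z$ distinct and of one color. For positive coefficients, Rado's theorem \cite{Ra} forces $c\in\{a,b,a+b\}$, and this condition is conjectured to be sufficient \cite[Conjecture~1]{Fr24}. The case $a=b=c$ is a problem of Erd\H os and Graham.

Two colors were handled for $x^2+y^2=z^2$ in \cite{HKM}, and by a different method in \cite{Le}. Monochromatic solutions are also known for special colorings: those coming from pretentious systems \cite{FM} and, when $a,b,c$ are squares, from level sets of multiplicative functions \cite{FKM23,AM}. For arbitrary colorings the literature treats equations in more variables \cite{CLP}, or pairs of variables \cite{FH,FKM23}. The closest result is that of Frantzikinakis, Klurman and Moreira \cite[Theorem~1.2]{FKM}: if $ac$ or $bc$ is a square, then $x$ and $y$ can be given the same color. We add the third variable.

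\begin{theorem}\label{T:main}
If $a,b,c\in\Z$ are nonzero and $a=c$ or $b=c$, then \eqref{E:abc} is partition regular.
\end{theorem}

Taking $b=2$ and $a=c=1$ gives $x^2+2y^2=z^2$, for which even the pair $x,z$ is only treated conditionally in \cite{FKM}. The next statement contains \cite[Theorem~1.2]{FKM}; the case where $bc$ is a square is symmetric.

\begin{corollary}
If $a,b,c\in\Z$ are nonzero and $ac$ is a square, then every finite coloring of $\N$ admits a solution of \eqref{E:abc} for which $x$, $y$ and $\sqrt{c/a}\,z$ are distinct integers of one color.
\end{corollary}

Indeed, write $c/a=(r/s)^2$ and apply Theorem~\ref{T:main} to $ax^2+by^2=az^2$, giving $n$ the color of $rn$.

\subsection{Density regularity results}
A set $S\subset\N$ is \emph{multiplicatively syndetic} if finitely many sets $\{n\colon qn\in S\}$ cover $\N$.

\begin{theorem}\label{T:density}
Let $b\in\Q\setminus\{0\}$. If $A\subset\N$ has positive upper density along a multiplicative F\o lner sequence and $S\subset\N$ is multiplicatively syndetic, then $x^2+by^2=z^2$ for some distinct $x,z\in A$ and $y\in S$.
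\end{theorem}

\subsection{Parametric form}
Fix $b\in\Q\setminus\{0\}$ and let
\[
x=x(t)=t^2-b,\qquad y=y(t)=2t,\qquad z=z(t)=t^2+b,
\]
so that $x^2+by^2=z^2$. A \emph{system} is a probability space $(X,\mu)$ with a measure preserving action $T$ of $(\Q_+,\times)$. We write $T_rF=F\circ T_{|r|}$.

\begin{theorem}\label{T:erg}
In any system, let $\mu(A)>0$ and suppose that finitely many translates of $S$ cover $X$ up to a null set. Then $\int T_{x(t)}\one_A\cdot T_{y(t)}\one_S\cdot T_{z(t)}\one_A\,d\mu>0$ for infinitely many $t\in\Q$.
\end{theorem}

Theorem~\ref{T:density} follows by Furstenberg's correspondence principle. For Theorem~\ref{T:main}, consider the pointwise limits of the colorings $q\mapsto\mathrm{color}(qk_j)$ of $\Q_+$, where every integer divides $k_j$ for large $j$. They form a compact invariant set. Take a minimal subset with an invariant measure, and let $A=S$ be the set of its points having a given color at $1$, chosen so that $A\ne\emptyset$. Now apply Theorem~\ref{T:erg} with the coefficient $b/a$ (if $a=c$).

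\subsection{The case $a+b=c$}
We do not prove the full conjecture. The case $a+b=c$, and in particular $x^2+y^2=2z^2$, is left open here. Section~\ref{S:uniform} needs one variable to be parametrized by a reducible form that vanishes where the other two agree.

\subsection{Notation}
We let $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$. The letters $p,\ell$ denote primes. We let $\CM$ be the group of completely multiplicative functions of modulus one, extended to $\Q\setminus\{0\}$ as even functions; it is the dual group of $\Q_+$. For a complex number $w$ we write $w^+=w$ and $w^-=\overline w$.

\section{Roadmap to the proofs}

We identify functions on a system with their lifts to its extensions, and we pass to standard models of countably generated factors when convenient. The invariant $\sigma$-algebra is $\CI$.

\begin{definition}
Let $P$ be a quadratic polynomial or binary form over $\Q$ with nonzero discriminant. Following \cite{FKM}, $f\in\CM$ is \emph{$P$-pretentious} if for some $\tau\in\R$ and Dirichlet character $\chi$ the series $\sum p^{-1}(1-\Re f(p)\overline{\chi(p)}p^{-i\tau})$, over the primes modulo which $P$ splits, converges. Otherwise $f$ is \emph{$P$-aperiodic}. When $P$ is reducible we omit it. A vector in a unitary representation of $\Q_+$ is given one of these names if its spectral measure is carried by such $f$.

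A bounded function $F$ on a system is \emph{uniform} if $\int\|n\mapsto F(T_n\omega)\|_{U^d[N]}\,d\mu(\omega)\to0$ as $N\to\infty$, for every $d$. (Seminorms of this kind appear in \cite{Fr25}.)
\end{definition}

The first step is to choose how to average over $t$. A \emph{mean} is a positive normalized linear functional on bounded functions. Vector-valued means are taken weakly.

\begin{proposition}\label{P:mean}
There is a mean $\E_t$ on $\Q$ with the following properties, in every system and every unitary representation.
\begin{enumerate}
\item[(M0)] $\E_t\varphi(at+r)=\E_t\varphi(t)=\E_t\E_s\varphi(t+1/s)$ for all $a,r\in\Q$ with $a\neq0$.
\item[(M1)] If $r_0,\dots,r_k\in\Q$ are distinct, $F_0,\dots,F_k$ are bounded, and $F_0$ is uniform, then $\E_t\int\prod_jT_{t+r_j}F_j\,d\mu=0$.
\item[(M2)] Let $P,P',P''$ be monic separable quadratics with the same splitting fields as $x,z,t^2-1$. If $F,G$ are bounded, $G$ is pretentious, and $F'\in L^2$ is $P$-aperiodic or $P'$-aperiodic, then $\E_t\int T_{P(t)}F\cdot T_{P''(t)}G\cdot T_{P'(t)}F'\,d\mu=0$.
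\item[(M3)] If $P,P'$ are monic separable quadratics with the same splitting field and $v$ is $P$-pretentious, then $\E_t\|T_{P(t)/P'(t)}v-v\|=0$.
\end{enumerate}
\end{proposition}

By (M0), bounded sets are null. For bounded functions we let
\[
\Lambda(F_1,F_2,F_3)=\E_t\int T_xF_1\cdot T_yF_2\cdot T_zF_3\,d\mu .
\]
We call a bounded $\phi$ \emph{negligible} if $\Lambda(F_1,\phi,F_3)=0$ for all bounded $F_1,F_3$ on every extension. For a monic quadratic $P$ we have
\begin{equation}\label{E:Pt}
P(t+1/s)=P(t)P_t(s)/s^2,\qquad y(t+1/s)=y(t)\,s(s+1/t)/s^2,
\end{equation}
where $P_t$ is monic and has the same splitting field as $P$.

\begin{lemma}\label{L:basic}
{\rm(i)} For $F\in L^2$ we have $\E_t\int T_xF\cdot T_z\overline F\,d\mu\ge|\int F\,d\mu|^2$.

{\rm(ii)} If $G$ is bounded and pretentious, then $G-\E(G|\CI)$ is negligible.
\end{lemma}
\begin{proof}
Let $\mathcal H_0$ be the space of functions that are both $x$-pretentious and $z$-pretentious. By (M2), the contraction $E=\E_tT_{z/x}$ vanishes on $\mathcal H_0^\perp$. On $\mathcal H_0$, (M0), \eqref{E:Pt} and (M3) give $E=E^2$. So $E$ is an orthogonal projection fixing the constants, which proves (i).

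For (ii), (M0), \eqref{E:Pt} and (M2) let us replace $F_3$ by its projection to $\mathcal H_0$. Write $\Lambda(F_1,G,F_3)=\E_t\int F_1\cdot T_{y/x}G\cdot T_{z/x}F_3\,d\mu$ and substitute $qt$ for $t$. By (M3), the only effect is to replace $G$ by $T_{1/q}G$. Now use the mean ergodic theorem.
\end{proof}

Let $\widehat\Q$ be the dual of $(\Q,+)$, written additively. It is a $\Q$-vector space, and $e(r\xi)$ denotes the value of $\xi$ at $r$. A \emph{quadratic variable} is a measurable $\xi\colon X\to\widehat\Q$ with $\xi\circ T_q=q^2\xi$ for all $q$. It satisfies
\begin{equation}\label{E:quad}
T_xe(-\xi/b)\cdot T_ze(\xi/b)=T_ye(\xi),\qquad \E(e(\xi)|\CI)=\one_{\xi=0}.
\end{equation}
For the second identity, average $e(q^2\xi)$ along an additive F\o lner sequence in $\Q$ and use van der Corput's lemma. Let $\CQ$ be the factor generated by $\CI$ and all quadratic variables.

\begin{proposition}\label{P:uniform}
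Uniform functions are negligible.
\end{proposition}

\begin{proposition}\label{P:structure}
Let $\psi\ne0$ be bounded and orthogonal to every negligible function on every extension. Then $\E(\psi|\CQ)\neq0$ on some extension.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:erg} assuming Propositions~\ref{P:mean} and \ref{P:structure}]
Let $\eta=\E_t\,T_{x/y}\one_A\cdot T_{z/y}\one_A$. Then $0\le\eta\le1$, and $\Lambda(\one_A,\phi,\one_A)=\int\eta\phi$ on every extension. As with Austin's sated extensions \cite{Au}, an inverse limit of nearly maximizing extensions lets us assume that no further extension increases $\|\E(\eta|\CQ)\|_2$. Negligible functions are orthogonal to $\eta$, and by \eqref{E:quad} they are orthogonal to $L^2(\CQ)$. So Proposition~\ref{P:structure}, applied to $\eta-\E(\eta|\CQ)$, shows that $\eta$ is $\CQ$-measurable.

For an invariant set $I$ and a quadratic variable $\xi$, let $F=\one_{I\cap A}\,e(-\xi/b)$. Then
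\[
\int_I\eta\,e(\xi)\,d\mu=\E_t\int T_xF\cdot T_z\overline F\,d\mu\ge0
\]
by Lemma~\ref{L:basic}(i), which also gives $\int\eta\ge\mu(A)^2$. By \eqref{E:quad}, $\eta$ therefore has an expansion $\sum_jc_je(\xi_j)$, orthogonal over $\CI$, with invariant $c_j\ge0$, $\xi_1=0$ and $c_1=\E(\eta|\CI)$. Multiplying such expansions, one factor at a time, gives
\[
\int\prod_{q\in\Phi}T_q\eta\,d\mu\ge\int\E(\eta|\CI)^{|\Phi|}\,d\mu>0
\]
for every finite $\Phi\subset\Q_+$. If the sets $T_q^{-1}S$, $q\in\Phi$, cover $X$, it follows that $\Lambda(\one_A,\one_S,\one_A)=\int_S\eta>0$.
\end{proof}

Property (M2) rests on a correlation estimate for two irreducible forms, proved in Section~\ref{S:corr}. Sections~\ref{S:mean}, \ref{S:uniform} and \ref{S:structure} prove the three propositions, in order.

\section{Vanishing of correlations for two irreducible forms}\label{S:corr}

\subsection{Statement}
The next result is the case of \cite[Conjecture~2]{FKM} that we need.

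\begin{theorem}\label{T:corr}
Let $P_1,P_2$ be non-proportional irreducible integral binary quadratic forms. Let $f_1,f_2\in\CM$, with $f_1$ being $P_1$-aperiodic. For every bounded convex $\mathcal C\subset\R^2$ and coset $\CR$ of $Q\Z^2$,
\[
\sum_{0\neq w\in N\mathcal C\cap\CR}f_1(P_1(w))\overline{f_2(P_2(w))}=o(N^2).
\]
\end{theorem}

The proof turns multiplicativity into near-invariance under a divisibility graph, in the tradition of \cite{Ka,Ta,HR}. It then shows that a long walk on this graph spreads out enough for a bilinear estimate to apply, a strategy that goes back to \cite{SX,BG}.

We use the following form of Hal\'asz's theorem: for all $\mathcal C$ and $\CR$,
\begin{equation}\label{E:halasz}
\sum_{0\neq w\in N\mathcal C\cap\CR}f_1(P_1(w))=o(N^2).
\end{equation}
Indeed, Hecke's expansion of the cutoffs reduces this to mean values of $f_1(\mathrm N\mathfrak a)\overline{\omega(\mathfrak a)}$ over ideals of the splitting field, with $\omega$ a unitary Hecke character. These vanish unless $f_1\circ\mathrm N$ is at finite pretentious distance from such a character $\omega$; see \cite{DMV}. In that case $\omega$ is at finite distance from its Galois conjugate, so equals it. By Hilbert's Theorem~90 it then factors through the norm, and $f_1$ is $P_1$-pretentious.

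\subsection{Averaging operators}
Let $h_i=\one_{N\mathcal C\cap\CR}\cdot f_i\circ P_i$ and $\|h\|^2=N^{-2}\sum_{w\in\Z^2}|h(w)|^2$. Let $\Pi_R$ be the Fourier projection to the frequencies within $R/N$ of a point of $\Q^2/\Z^2$ of order at most $R$. Functions in its range are said to have \emph{level} $R$. Fix $\varepsilon>0$.

If $P_i=\alpha m^2+\beta mn+\gamma n^2$, let $J_i=\left(\begin{smallmatrix}-\beta&-2\gamma\\2\alpha&\beta\end{smallmatrix}\right)$ and $\CO_i=\Z[J_i]$. Then $P_i(\tau w)=\det\tau\cdot P_i(w)$ for $\tau\in\CO_i$. We write $\bar\tau$ for the adjugate and $\tau\mid w$ for $w\in\tau\Z^2$. Fix a small $\kappa>0$ and cut the large integers into blocks $[Y,(1+\kappa)Y)$. By Hecke's prime number theorem, each block contains $n_Y\asymp Y/\log Y$ primes $p$ for which we can fix $\pi_p\in\CO_i$ with
\[
\det\pi_p=p,\qquad \pi_p\equiv1\pmod Q,\qquad |\pi_p/\sqrt p-1|\le\kappa .
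\]
Only these primes \emph{of type $i$} are used below. Modulo $p$, the lattices $\pi_p\Z^2$ and $\bar\pi_p\Z^2$ are the two lines on which $P_i$ vanishes.

Let $D_Yh(w)=\E_p\overline{f_i(p)}h(\pi_pw)$, the average being over the block. For a union of blocks $I$, let $L=\sum_{p\in I}1/p$ and $c_Y=n_Y/(YL)$, so that $\sum c_Y\le2$. Put $K_I=\sum_Yc_YYD_Y^*D_Y$. Explicitly,
\[
K_Ih(w)=\frac1L\sum_{p\in I,\ \pi_p\mid w}\E_{p'}\,f_i(p/p')\,h(\pi_{p'}\pi_p^{-1}w),
\]
where $p'$ runs over the block of $p$. Thus a step of $K_I$ is a \emph{down move} $\pi_p^{-1}$ followed by a random \emph{up move} $\pi_{p'}$. It preserves $\CR$ and displaces $w$ by $O(\kappa|w|)$. By the Tur\'an--Kubilius inequality we can fix $\kappa$ so that, for large $N$,
\begin{equation}\label{E:TK}
\|K_Ih_i-h_i\|\le\varepsilon\qquad\text{whenever $I\subset[1,N^{1/10}]$ and $L$ is large enough.}
\end{equation}

Take $c>0$ small and call the primes of type $1$ in $I_1=[(\log N)^c,(\log N)^{1/2}]$ and of type $2$ in $I_2=[(\log N)^{c^3},(\log N)^{c^2}]$ \emph{small}. Let $\mathcal W$ consist of the $w$ that are not multiples of a small prime and have at most $2L_i$ divisors $\pi_p$ with $p\in I_i$, for $i=1,2$. Put
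\[
K_i=\one_{\mathcal W}K_{I_i}\one_{\mathcal W},\qquad A=K_1K_2K_1 .
\]
The $K_i$ are positive semidefinite with absolute row sums at most $2$. If $c$ is small enough, then $\|K_ih_i-h_i\|\ll\varepsilon$.

The \emph{weight} of a walk is the absolute value of its coefficient. Let $k_w(g)$ be the total weight of the walks of $A^B$ that start at $w$ and whose moves have product $g$. Implied constants may depend on $B$.

\begin{lemma}\label{L:spread}
For every $w$ and form $P'$ we have $k_w\{g\colon P_1\circ g\text{ is proportional to }P'\}\ll(\log N)^{-c^3B/6}$.
\end{lemma}
\begin{proof}
We may assume that $P'=P_1\circ g$ for some walk, so that $P'$ has height $(\log N)^{O(B)}$. Along a walk with partial product $g$, let $F$ be the primitive form proportional to $P'\circ g^{-1}$. Call a prime $q\in I_2$ of type $2$ \emph{singular} if it divides the discriminant of $F$. There are $O(1)$ singular primes at any time, and only a move at $q$ can change the status of $q$. The walks in question end with none.

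Each of the $B$ steps of type $2$ follows a random up move $v\mapsto\pi v$ of type $1$, from some block $Y$. For a given $q$, the condition $\pi_q\mid\pi v$ confines $\pi$ to a subgroup of index $q$ in $\CO_1$. Otherwise the line $\pi_q\Z^2$ modulo $q$ would be $J_1$-invariant and $q$ would divide the resultant of $P_1,P_2$. Since $Y\ge q^2$, this condition has probability $O(\log Y/q)=O(q^{-1/2})$. Also, $F$ becomes proportional to $P_2$ for at most two choices of $\pi$.

Hence, outside weight $O((\log N)^{-c^3/2})$, the down prime of the next step is not singular and $F$ is not proportional to $P_2$. Outside a similar weight, its up prime $q$ is neither singular nor a divisor of the nonzero resultant of $F$ and $P_2$. Then $F\circ\bar\pi_q$ is primitive at $q$, so $q$ becomes singular and the number of singular primes grows. Any other step lowers this number by at most $2$. So at least $B/3$ steps must be of the other kind.
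\end{proof}

\subsection{Minor arcs}

\begin{proposition}\label{P:minor}
For every small $\theta>0$ there is $C_1$ such that for every $C_2>C_1$ there is $B$ with
\[
\|(1-\Pi_{N^\theta})\,YA^BD_Y^*D_Yh_1\|=o(1),
\]
uniformly over blocks of type $1$ with $(\log N)^{C_1}\le Y\le(\log N)^{C_2}$.
\end{proposition}
\begin{proof}
Let $D=N^{\theta'}$ and $R=D^2$, where $\theta'$ is a small multiple of $\theta$. Let $\nu$ be small in terms of $\theta'$, and $C_1=100/\nu^2$. Choose $B$ so that the bound in Lemma~\ref{L:spread} is $O(Y^{-3})$. Define $l$ by $Y^l\le N^2/D<Y^{l+1}$. Then $(\log N)^l\le N^{\nu^2/50}$ and $O(1)^l=N^{o(1)}$. Put $u=\sqrt YD_Yh_1$, so that $\|u\|\ll1$ and $|u|\le\sqrt Y$. Below, $p$ and $p'$ lie in the block $Y$.

\smallskip
\emph{Step 1: confining the small primes.} Let $H=\lfloor(\log N)^{1/4}\rfloor$. We work on \emph{states} $(w,\mathbf n)$, where $\mathbf n$ has one coordinate in $[H]$ for each small prime and is uniformly distributed. A small step $\pi_{q'}\pi_q^{-1}$ lowers $n_q$ and raises $n_{q'}$ by one, and it is deleted if it leaves this range. By Cauchy--Schwarz this changes $\sqrt YA^BD_Y^*u$ by $O(H^{-1/2}\log Y)=o(1)$ in norm. At the end we average over $\mathbf n$.

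Let $\gamma$ be a partial product of a walk from $w$, and let $q$ be small. The lattices $\gamma^{-1}\Z_q^2$ contain $w$ as a primitive vector, consecutive ones are nested, and their covolumes lie between $q^{-H}$ and $q^H$. Each has a unique sublattice of covolume $q^H$ containing $w$, so these sublattices all equal $\Z_qw+q^H\Z_q^2$. Thus $q^H\gamma$ is $q$-integral. It follows that all conditions at small primes, along walks of any length, depend only on the \emph{residue} $(w\bmod Q_0,\mathbf n)$ of the initial state, where $Q_0=\prod q^{H+2}$. There are $N^{o(1)}$ residues.

\smallskip
\emph{Step 2: removing heavy classes.} Let $k$ be the analogue of $k_w$ for a given state. Call the lines $g^{-1}\pi_p\Z^2$ and $g^{-1}\bar\pi_p\Z^2$ modulo $p$ the \emph{lower} and \emph{upper class} of $g$ at $p$. If $g,g'$ have the same lower class, or the same upper class, then $p$ divides the resultant of $P_1\circ g$ and $P_1\circ g'$. This happens for $O(1)$ primes $p$ unless the two forms are proportional. So by Lemma~\ref{L:spread}, for either kind of class and any set $\mathcal E$ of matrices,
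\begin{equation}\label{E:collide}
\E_p\sum_{\text{classes }\mathcal K\text{ at }p}k(\mathcal E\cap\mathcal K)^2\ll k(\mathcal E)\Big(\frac{k(\mathcal E)\log Y}{Y}+\frac1{Y^3}\Big).
\end{equation}
Let $\bB$ be $\sqrt YA^BD_Y^*$, restricted to rows with $|w|\le N^2$, after deleting each term $(g,p)$ whose lower class has $k$-mass above $Y^{\nu-1}$. For a fixed residue, the condition $\pi_p\mid gw$ has density $1/p$. So by \eqref{E:collide} the deleted terms, applied to $u$, have normalized $\ell^1$ norm $O(Y^{-\nu}\log Y)$. They are bounded by $(\log N)^2$, so their norm is $o(1)$. It suffices to treat $\bB u$.

The operator $\bA=\bB\bB^*$ has absolute row sums at most $(\log N)^2$. One of its steps consists of a small walk $g$, a down move $\pi_{p'}^{-1}$, an up move $\pi_p$, and another small walk. The two middle moves together have weight $Y/n_Y^2$.

\smallskip
\emph{Step 3: long walks seldom repeat a prime.} Let $\CG$ be the set of $w$ with $N^{1-\nu}\le|w|\le CN$ and content at most $N^\nu$, where $C$ is large. Call a step of $\bA^l$ \emph{exceptional} if one of the following holds:
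\begin{enumerate}[(a)]
\item the matrices with the same lower class at $p'$ and upper class at $p$ as $g$ have mass above $Y^{2\nu-2}$;
\item $p$ has already occurred, or divides $P_1(v)$, where $v$ is the vector to which $\pi_p$ is applied;
\item $p'$ has already occurred and the down move does not lower the content.
\end{enumerate}
Whatever the past, exceptional steps have total weight at most $Y^{-\nu}(\log N)^3$. For (a), apply \eqref{E:collide} with $\mathcal E$ a lower class at $p'$ that was not deleted. For (b), there are $O(\log N)$ such $p$. For (c), there are at most $2l$ such $p'$, and each prescribes the lower class of $g$. So walks with at least $\nu l$ exceptional steps have weight at most $N^{-\nu^2}$ in each row.

The content can only rise at a step satisfying (b). Hence a remaining walk from $\CG$ lowers it at most $2\nu l$ times. Call a step \emph{clean} if (a) fails and $p,p'$ each occur only once in the walk. Then such a walk has at most $10\nu l$ steps that are not clean.

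An \emph{itinerary} is an initial residue together with a sequence of moves. It determines the coefficient of the walk and which steps are clean. Call it \emph{good} if at most $10\nu l$ steps are not clean. The divisibility conditions at the primes $p'$ define a lattice $\Gamma$ of initial vectors, of index $Y^lN^{O(\nu)}$ if the itinerary is good. Let $M$ be a reduced basis matrix of $\Gamma$, with columns of dyadic sizes $Z_1\le Z_2$, and let $Z=Z_1Z_2$. If $\Gamma$ meets $\CG$, then $Z_2\ll N$, since multiples of the first column with content at most $N^\nu$ are too short. Moreover $\Gamma\cap\CG\subset M\CU$, where
\[
\CU=\{v=(m,n)\colon \gcd(m,n)\le N^\nu,\ N^{1-\nu}\ll|m|Z_1+|n|Z_2\ll N\}.
\]
We have $|\CU|\le DN^{O(\nu)}$. Let $\bM$ be the part of $\bA^l$ coming from good itineraries whose lattice meets $\CG$ and from initial vectors in $M\CU$. Schur's test gives
\begin{equation}\label{E:schur}
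\|\one_{\CG}(\bA^l-\bM)\|\le N^{-\nu^2/3},\qquad\|\bM\|\le(\log N)^{2l}.
\end{equation}

\smallskip
\emph{Step 4: the weight of one matrix.} Fix an initial residue, the product $\gamma$ of all moves, and the positions of the clean steps. At a clean step, $p$ and $p'$ occur in $\det\gamma$, which leaves $(2l)^2$ choices. If $\gamma_0$ is the product of the earlier moves, then
\[
\gamma^{-1}\Z_{p'}^2=(g\gamma_0)^{-1}\pi_{p'}\Z_{p'}^2,\qquad\gamma^{-1}\Z_p^2=(g\gamma_0)^{-1}\pi_p^{-1}\Z_p^2 .
\]
So the two classes in (a) are prescribed, and the step has weight $O(l^2Y^{2\nu-2}Y/n_Y^2)\le Y^{3\nu-3}$. Any other step has total weight $O(Y)$. Hence good itineraries with product $\gamma$ have total weight at most $Y^{-3l}N^{O(\nu)}$.

\smallskip
\emph{Step 5: a bilinear estimate.} We claim that
\begin{equation}\label{E:bilinear}
\|(1-\Pi_R)\bM\|\le D^{-1/2}N^{O(\nu)}.
\end{equation}
At a cost of $N^{o(1)}$ we may fix $Z_1,Z_2$, the initial and final $\mathbf n$, and $v\bmod Q_0$. Let $M'=\gamma M$. It has entries in $Q_0^{-1}\Z$ and columns of size at most $N^{o(1)}Z_i$. By Step 4, it suffices to prove
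\[
\sum_{M,M'}|S(M,M')|\le Z^3D^{-1/2}N^{O(\nu)},\qquad S(M,M')=\sum_{v\in\CU'}\overline{h(Mv)}\,h'(M'v),
\]
whenever $\CU'\subset\CU$, $\sum|h|^2=\sum|h'|^2=1$ and $\Pi_Rh=0$. For $v\in\CU$, the number of $M$, or of $M'$, with a given value at $v$ is at most $N^{O(\nu)}(Z/N)^2=N^{O(\nu)}Z/D$.

Majorize the range of $M$ by $\varphi(m_1/Z_1)\varphi(m_2/Z_2)$, where $m_1,m_2$ are the columns and $\varphi\ge0$ is a Schwartz function with compactly supported Fourier transform. Expand $\sum_M|S|^2$, and consider non-parallel $v=(m,n)$, $v'=(m',n')$. By Poisson summation, frequencies $\eta,\eta'$ of $h$ contribute only if
\[
\|m\eta-m'\eta'\|_{\R^2/\Z^2}\ll1/Z_1,\qquad\|n\eta-n'\eta'\|_{\R^2/\Z^2}\ll1/Z_2 .
\]
Then $\|d\eta\|_{\R^2/\Z^2}\ll N/Z$ for $d=|mn'-m'n|$, and $0<d\ll N^2/Z$. But $\widehat h$ vanishes at such $\eta$. So only parallel pairs contribute, and each $v$ lies in $N^{O(\nu)}$ of them. Therefore
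\[
\sum_{M,M'}|S|^2\le N^{O(\nu)}\frac ZD\sum_{M'}\sum_{v\in\CU}|h'(M'v)|^2\le N^{O(\nu)}\frac{Z^2}D .
\]
There are at most $Z^4N^{o(1)}$ pairs $(M,M')$, and Cauchy--Schwarz proves the claim.

\smallskip
\emph{Step 6: conclusion.} Fix $\delta>0$. By the spectral theorem, $\bB u=\bA^lu'+O(\delta)$ with $\|u'\|\ll\delta^{-2l}=N^{o(1)}$. Since $\bB u$ is bounded by $(\log N)^2$ and supported on $|w|\le CN$, its restriction to the complement of $\CG$ has norm $o(1)$. So \eqref{E:schur} and \eqref{E:bilinear} give $\bB u=\one_{\CG}\Psi+O(\delta)$, where $\Psi=\Pi_R\bM u'$. After averaging over $\mathbf n$, the function $\Psi$ has level $R$ and norm at most $R$, hence supremum $O(R^4)$. By truncated M\"obius inversion and Fourier truncation, $\one_{\CG}$ is within $R^{-5}$ of a function of level $R^{O(1)}$. So $\one_{\CG}\Psi$ is within $o(1)$ of a function of level $R^{O(1)}\le N^\theta$.
\end{proof}

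Suppose that Theorem~\ref{T:corr} fails along a sequence of $N$, and pass to an ultraproduct of the Hilbert spaces along it. There let $\Pi=\lim_{\theta\to0}\Pi_{N^\theta}$. Each $K_i$ is built from rational matrices of height $N^{o(1)}$ and cutoffs of period $N^{o(1)}$, so it takes level $N^\theta$ to level $N^{2\theta}$. Being self-adjoint, it commutes with $\Pi$.

Given $\theta$, take $C_1$ as in Proposition~\ref{P:minor}, then $C_2$ so that \eqref{E:TK} holds for $I=[(\log N)^{C_1},(\log N)^{C_2}]$, and then $B$. Choose a polynomial $\rho(s)$ divisible by $s^B$ with $|\rho|\le2$ and $\sqrt s\,|1-\rho(s)|\le\varepsilon$ on $[0,8]$. As $K_2^2\le2K_2$, we have $\|K_2K_1(1-\rho(A))\|\ll\varepsilon$. Hence
\[
K_2h_1=K_2K_1\rho(A)K_Ih_1+O(\varepsilon).
\]
By Proposition~\ref{P:minor}, the main term has level $N^{2\theta}$. Letting $\theta\to0$ gives $K_2h_1=\Pi K_2h_1+O(\varepsilon)$. Using $K_2h_2=h_2+O(\varepsilon)$ twice, we obtain
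\begin{equation}\label{E:major}
\langle h_1,h_2\rangle=\langle K_2h_1,h_2\rangle+O(\varepsilon)=\langle\Pi h_1,K_2h_2\rangle+O(\varepsilon)=\langle\Pi h_1,\Pi h_2\rangle+O(\varepsilon).
\end{equation}

\subsection{Major arcs}
It remains to show that the last inner product is $O(\varepsilon)$. Apply \eqref{E:TK} with $I=[N^{c'},N^{1/10}]$ for a small $c'$. This gives $h_i=\sum_Yc_YYD_Y^*u_Y+O(\varepsilon)$, where $u_Y=D_Yh_i$ is bounded and supported on $|w|\ll N_Y=N/\sqrt Y$. Let $\theta$ be much smaller than $c'$. By pigeonholing, choose $R\in[N^\theta,N^{2\theta}]$ so that $h_i$ and, on average, the $u_Y$ have relative mass $o(1)$ between the levels $R/10$ and $10R$, each at its own scale.

Fix a Schwartz function $\varphi$ whose Fourier transform is $1$ on the unit ball and $0$ outside its double. To a function $u$ at scale $N'$ attach $u^\flat(w,s)=\sum_ae(a\cdot w)u_a(s)\in L^2(\widehat\Z^2\times\R^2)$. Here $a\in\Q^2/\Z^2$ has order at most $R$, and
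\[
u_a(s)=(R/N')^2\sum_wu(w)e(-a\cdot w)\varphi(R(s-w/N')).
\]
By Plancherel's theorem and the choice of $R$,
\[
\langle\Pi_Rh_1,\Pi_Rh_2\rangle=\langle h_1^\flat,h_2^\flat\rangle+o(1),\qquad h_i^\flat=\sum_Yc_Y\mathsf T_{i,Y}u_Y^\flat+O(\varepsilon),
\]
where $\mathsf T_{i,Y}v=\E_p\,f_i(p)(Y/p)\,v\circ(\pi_p,\pi_p/\sqrt Y)^{-1}$. Moving a real matrix by $O(R^{-2})$ changes the image of $u_Y^\flat$ by $O(1/R)$, so we may smooth $\mathsf T_{i,Y}$ at that scale. Let $\mathbb T_i$ be the torus of units of $\CO_i$. By the upper bound sieve, on the frequencies $a$ of any order $q\le R$, the smoothed operator is integration against a function on $\mathbb T_i(\Z/q\Z)\times\mathbb T_i(\R)$. This function is supported near $1$ in the real variable and is bounded independently of $q,R,Y$.

We show that $\|\mathsf T_2^*\mathsf T_1u_Y^\flat\|\ll\varepsilon$ for any two such operators and $u_Y=D_Yh_1$. Since $P_1,P_2$ have no common root, $J_1$, $J_2$ and a generic $\mathbb T_2$-conjugate of $J_1$ span $\mathfrak{sl}_2$. So multiplication $\mathbb T_1\times\mathbb T_2\times\mathbb T_1\to GL_2$ is generically smooth. Over $\R$ (near $1$) and over each $\Z_\ell$, the image of Haar measure thus has an integrable density. For large $\ell$, Hensel's lemma shows that this density is $O(1)$ after discarding measure $O(1/\ell)$. Hence the $\ell$-adic densities are uniformly integrable.

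Consider an irreducible constituent $\otimes\rho_\ell$ for $GL_2(\widehat\Z)$, single out one $\ell$, and condition on all other coordinates in $\mathsf T_1$ and $\mathsf T_2$. What remains is an operator $\mathsf S$ at $\ell$ such that $\mathsf S^*\mathsf S=\rho_\ell(F)$, with $|F|$ at most a constant times the above density. Since $\|\rho_\ell(F')\|\le\|F'\|_2/\sqrt{\dim\rho_\ell}$, truncation shows that $\|\mathsf S\|\to0$ uniformly as $\dim\rho_\ell\to\infty$. Nontrivial representations of $SL_2(\Z_\ell)$ have dimension at least $(\ell-1)/2$, and only finitely many are irreducible of a given dimension. So there is $K$ such that $\|\mathsf T_2^*\mathsf T_1\|\le\varepsilon$ on the orthogonal complement of the vectors fixed by the principal congruence subgroup $\Gamma(K)$ of $SL_2(\widehat\Z)$.

The group $\Gamma(K)$ has $O_K(1)$ orbits on the $a$ of order $q$, each of size $\gg_Kq^2$. By M\"obius inversion, the sum of $e(a\cdot w)$ over an orbit has mean modulus at most the number $d(q)$ of divisors of $q$. As $u_Y$ is bounded, the $\Gamma(K)$-fixed part of $u_Y^\flat$ of order $q$ has norm $O_K(d(q)/q)$. This is square-summable, so we are left with boundedly many $a$.

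For these, the functions $u_a$ are bounded, decay rapidly outside a fixed ball, and tend weakly to $0$ by \eqref{E:halasz}. Their contribution to $\|\mathsf T_2^*\mathsf T_1u_Y^\flat\|^2$ is bounded by finitely many integrals $\int F_0(g)|\langle u_a\circ g,u_{a'}\rangle|\,dg$, with a fixed $F_0\in L^1(GL_2(\R))$ of compact support. These tend to $0$. Indeed, for a cutoff $\phi$,
\[
\int\phi(g)|\langle u_a\circ g,u_{a'}\rangle|^2dg=\iint\overline{u_{a'}(s)}u_{a'}(s')\int\phi(g)u_a(gs)\overline{u_a(gs')}\,dg\,ds\,ds',
\]
and the inner integral tends to $0$ for non-parallel $s,s'$. Letting $\theta\to0$, we get $\langle\Pi h_1,\Pi h_2\rangle=O(\varepsilon)$. With \eqref{E:major}, this proves Theorem~\ref{T:corr}.\qed

\section{Construction of the mean}\label{S:mean}

We use two results of \cite{FKM}. Let $Q=\prod_{p\le K}p^{2K}$.
\begin{enumerate}[(A)]
\item (\cite[Theorem~3.1]{FKM}.) Let $P$ be a product of two independent linear forms, let $P'$ be an irreducible binary quadratic form, and let $f\in\CM$ be aperiodic. Then $f(P)\overline{f(P')}$ has mean zero over the points $(Qm+1,Qn)$, $m,n\in\N$, of any convex cone.
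\item (\cite[Propositions~4.7, 4.9, and Lemma~6.1]{FKM}.) Let $P$ be an integral binary quadratic form with nonzero discriminant and $P(1,0)=1$, and let $f$ be $P$-pretentious with parameter $\tau$. There are numbers $c_{K,N}$, depending only on $f$ and the splitting field of $P$, such that
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\E_{m,n\in[N]}\big|f(P(Qm+1,Qn))-|P(Qm,Qn)|^{i\tau}c_{K,N}\big|=0 .
\]
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{P:mean}]
Let $t=(Qm+1)/(dQn)$, where $(m,n)$ is uniform in $[N]^2$ subject to $t\ge d$. Take limits along ultrafilters, first $N\to\infty$, then $K\to\infty$, then $d\to\infty$ through the factorials. For large $d$, a given monic quadratic in $t$ is $(dQn)^{-2}$ times an integral form in $(Qm+1,Qn)$ with leading coefficient $1$.

The resulting mean satisfies (M1): cancel the common denominator by invariance of $\mu$, and apply the generalized von Neumann inequality \cite[Proposition~7.1]{GT10} at each point of $X$. It satisfies (M3) by (B) and the spectral theorem, since $P(t)/P'(t)\to1$ as $t\to\infty$. For (M2), write the integral as $\int F\cdot T_{P''/P}G\cdot T_{P'/P}F'$. By (B), $T_{P''/P}G$ is close in mean square to a bounded function independent of $(m,n)$. At most one of $P,P'$ is reducible, and they have different splitting fields. So Theorem~\ref{T:corr} or (A) gives $\|\E_{m,n}T_{P'/P}F'\|\to0$ as $N\to\infty$.

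The means satisfying (M1)--(M3) form a compact convex set that the affine group of $\Q$ preserves. This group is amenable, so the set $\mathcal S$ of its fixed points there is nonempty. (Affine invariant means were used in Ramsey theory in \cite{BM}.) Define a product by
\[
(\E*\E')\varphi=\E_t\E'_s\,\varphi(t+1/s).
\]
It preserves affine invariance. It preserves (M1)--(M3) by \eqref{E:Pt} and the identity $t+r+1/s=(t+r)(s+(t+r)^{-1})/s$. It is associative on $\mathcal S$, because
\[
t+\frac1{s+1/u}=t+\frac1s-\frac1{s^2u+s},
\]
and it is continuous in the first factor. Ellis's lemma gives an idempotent in $\mathcal S$, and this satisfies (M0).
\end{proof}

\section{Uniform functions are negligible}\label{S:uniform}

The following union bound is used twice. A related use of large deviations appears in \cite{Ta}.

\begin{lemma}\label{L:count}
Let $\E$ be a mean, and let $X_\ee$ $(\ee\in E)$ and $Y_v$ $(v\in V)$ be nonempty finite families of functions bounded by $1$. Let each $Z_\ee$ be a product of at most five of the $Y_v$. Suppose that $|\E\prod_{\ee\in E'}X_\ee^{\pm}|\le2^{-|E|}$ for every nonempty $E'\subset E$ and all signs. Then $\min_\ee|\E X_\ee Z_\ee|\ll(|V|/|E|)^{1/3}$.
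\end{lemma}
\begin{proof}
We may assume that $\lambda=(|V|/|E|)^{1/3}\le1/2$ and, inserting phases, that $\E X_\ee Z_\ee\ge0$. For constants $|c_\ee|\le1$,
\[
\E\exp\Big(\lambda\Re\sum c_\ee X_\ee\Big)\le e^{\lambda^2|E|}\,\E\prod(1+\lambda\Re c_\ee X_\ee)\le2e^{\lambda^2|E|}.
\]
Rounding each $Y_v$ to precision $\lambda$ leaves $O(1/\lambda)^{2|V|}$ possible vectors $(Z_\ee)$. Summing over them and using Jensen's inequality gives $\E\sum X_\ee Z_\ee\ll\lambda|E|+\lambda^{-1}|V|\log(1/\lambda)\ll\lambda|E|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:uniform}]
Suppose that $|F_i|\le1$, $F_2$ is uniform, and $|\Lambda(F_1,F_2,F_3)|=\delta>0$.

\smallskip
\emph{Eliminating $x$ and $z$.} For $P=t^2+D$, consider the group law
\[
t\circ s=\frac{ts-D}{t+s}=t-\frac{P(t)}{t+s}.
\]
By (M0), $\E_t\E_s\varphi(t\circ s)=\E_t\varphi(t)$. Let $W$ be a bounded Hilbert space valued function. Expand $\E_{s_1}\cdots\E_{s_n}\|\frac1n\sum_jW(s_j\circ\dots\circ s_n)\|^2$ and let $n\to\infty$. This gives
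\begin{equation}\label{E:vdc}
\Re\,\E_t\E_s\langle W(s),W(t\circ s)\rangle\ge\|\E_sW(s)\|^2 .
\end{equation}
For a M\"obius map $\gamma$, write $(P|\gamma)(s)=P(\gamma s)/\gamma'(s)$. This is a polynomial of degree at most $2$ with the same discriminant. Let $\gamma_1s=t\circ s$ for $P=x$, and $\gamma_2s=t'\circ s$ for $P=z$. Then $x|\gamma_1=x$ and $z|\gamma_2=z$. Apply \eqref{E:vdc} for $x$ to $W=T_{y/x}F_2\cdot T_{z/x}F_3$. Then, for each $t$, apply it for $z$ to $T_z^{-1}(T_yF_2\cdot T_{y|\gamma_1}\overline{F_2}\cdot T_{z|\gamma_1}\overline{F_3})$. We find that
\begin{equation}\label{E:five}
\Big|\E_s\int T_{2s}F_2\cdot\prod_{l=1}^5T_{R_l(s)}G_l\,d\mu\Big|\ge\frac{\delta^4}2
\end{equation}
for a set of $\tau=(t,t')$ that is not $\E_t\E_{t'}$-null, and hence is Zariski dense. Here each $G_l$ is one of $F_2^\pm,F_3^\pm$, and $R_1,\dots,R_5$ are
\[
y|\gamma_1,\quad z|\gamma_1,\quad y|\gamma_2,\quad y|\gamma_1\gamma_2,\quad z|\gamma_1\gamma_2 .
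\]

Complete the square: $R_l(s)=a_lS_l((s-r_l)/a_l)$, with $S_l\in\{s^2-1,s^2+b\}$ and $a_l,r_l\in\Q(\tau)$. We claim that the ten functions $a_l,r_l$ are linearly independent. It suffices to check this for the ten zeros of the $R_l$. Four of them are $\gamma_1^{-1}\rho$ with $\rho\in\{0,\infty,\pm\sqrt{-b}\}$. These are nonconstant M\"obius functions of $t$ with distinct poles $t=\rho$. The other six are $\gamma_2^{-1}\rho'$, where $\rho'$ is $0$, $\infty$, or one of the first four. These are nonconstant M\"obius functions of $t'$ with distinct poles $t'=\rho'$. The claim follows.

\smallskip
\emph{A configuration with many linear forms.} Let $Y_{l,\alpha,\rho}(s)=T_{\alpha S_l((s-\rho)/\alpha)}G_l$. By affine invariance of the mean and invariance of $\mu$, \eqref{E:five} gives, for all $a\ne0$ and $r$,
\begin{equation}\label{E:five'}
\Big|\E_s\int T_{2(s-r)}F_2\cdot\prod_lY_{l,aa_l,r+ar_l}(s)\,d\mu\Big|\ge\frac{\delta^4}2 .
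\end{equation}
Take independent variables $\tau_1,\dots,\tau_M$, and let $\mathcal A_j$ be the set of the $5^{M-1}$ products $\prod_{i\ne j}a_{l_i}(\tau_i)$. By the claim, the functions $ar_l(\tau_j)$ with $j\in[M]$, $a\in\mathcal A_j$, $l\in[5]$ are linearly independent. Let $\Omega$ be a box in the free abelian group generated by the differences $a(r_l-r_1)(\tau_j)$. Take it so large that its translates by $0$ and the generators cover at most $2|\Omega|$ points.

Let $E$ be the set of triples $(j,a,\rho)$ with $a\in\mathcal A_j$ and $\rho\in\Omega$, and put $r=\rho-ar_1(\tau_j)$. These $r$ are distinct rational functions. By Zariski density we can specialize the $\tau_j$ to points satisfying \eqref{E:five} so that they stay distinct. The $|E|=M5^{M-1}|\Omega|$ corresponding instances of \eqref{E:five'} involve at most $10\cdot5^M|\Omega|$ functions $Y$. By (M1), the functions $T_{2(s-r)}F_2$ satisfy the hypothesis of Lemma~\ref{L:count}. Hence $\delta^4\ll M^{-1/3}$, which is false for large $M$.
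\end{proof}

\section{Proof of the structure result}\label{S:structure}

We now prove Proposition~\ref{P:structure}. Assume that $|\psi|\le1$. Since $\psi$ is not negligible, it is not uniform. Replace $X$ by an ultrapower with Loeb measure. There are then $d\in\N$ and an infinite hyperinteger $N$ such that $\psi_\omega(m)=\psi(T_m\omega)$ has non-infinitesimal $U^{d+1}[N]$ norm for a set of $\omega$ of positive measure. We may take $d\ge2$. The Loeb space $X\times[N]$, with $T$ acting on the first coordinate, is an extension of our system via $(\omega,m)\mapsto T_m\omega$.

\subsection{Local means}
Let $\BB=\widehat\Z\times\R_+$ with additive Haar measure. Multiplication by $q\in\N$ is a measure preserving injection of $\BB$. A hyperinteger $m\asymp N$ has an image $\beta(m)\in\BB$, given by its residues and the standard part of $m/N$. A \emph{box} is the product of a residue class and a compact interval; we also view it as a set of hyperintegers. For an internal bounded sequence $h$, let $[h]\in L^\infty(\BB)$ be defined by $\int_I[h]=\operatorname{st}\frac1N\sum_{m\in I}h(m)$ for all boxes $I$. Then $[h(q\,\cdot)](\beta)=[h](q\beta)$.

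\begin{lemma}\label{L:pret}
Let $\varphi$ be a bounded measurable map from $\BB$ to a separable unitary representation, with $\varphi(q\beta)=T_q\varphi(\beta)$ for $q\in\N$. Then $\varphi(\beta)$ is pretentious for almost every $\beta$.
\end{lemma}
\begin{proof}
By the spectral theorem, and after normalizing moduli, it suffices to show that a bounded scalar $\varphi$ with $\varphi(q\beta)=f(q)\varphi(\beta)$ vanishes if $f$ is aperiodic. Let $I$ be a box and let $w$ be large. Write $\beta=v\beta'$, where $v\in\N$ is $w$-smooth and $\beta'$ is a unit at all $p\le w$. Letting $1/U$ be the real coordinate of $\beta'$, we get
\[
\Big|\int_I\varphi\Big|\ll\frac1{\log w}\int_0^\infty\max_r\Big|\frac1U\sum_{v\in UJ,\ v\equiv r\,(k)}f(v)\Big|\,\frac{dU}U,
\]
where $J$ and $k$ are the interval and modulus of $I$, and $v$ is $w$-smooth. By Mertens' estimates, the ranges $U\le w^\varepsilon$ and $U\ge w^{1/\varepsilon}$ contribute $O(\varepsilon)+o(1)$. In between, the inner average is $o(1)$ as $w\to\infty$ by Hal\'asz's theorem.
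\end{proof}

\subsection{Nilsequences and their frequencies}
Let $V_i$ be the $\Q$-vector space of hyperreals modulo hyperrationals with standard denominator and modulo $O(N^{-i})$. Let $V=V_1\oplus\dots\oplus V_d$, with $q\in\Q_+$ acting on $V_i$ by $q^i$.

Let $H/\Gamma$ be a filtered nilmanifold of degree at most $d$, with $H$ connected, simply connected and of step $s$. Let $H_s$ be the last nontrivial term of the lower central series. Let $\Phi$ be a Lipschitz function bounded by $1$ that transforms under $H_s$ by a nontrivial character $e(\theta)$. Then $\Theta(v_1,\dots,v_s)=\theta([v_1,\dots,v_s])$ is a nonzero multilinear form on the rational points of $H/[H,H]$. Let $\mathfrak a$ be the quotient of this space by the vectors that annihilate $\Theta$ in every slot.

The nonconstant coefficients of the horizontal part of an internal polynomial sequence $g$ define $\alpha(g)\in\mathfrak a\otimes V$, and $\alpha(g(q\,\cdot))=q\cdot\alpha(g)$. Call $\alpha$ \emph{full} if it lies in no $L\otimes V$ with $L$ a proper subspace of $\mathfrak a$. We need the following fact.
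\begin{enumerate}
\item[(N)] Given $k$, signs, and $\delta>0$, there is a finite family of subspaces $L\subset\mathfrak a^k$, on each of which $\sum_j\pm\Theta_j$ vanishes, with this property. If $\prod_{j\le k}\Phi(g_j(m)\Gamma)^\pm$ has average at least $\delta$ in modulus on some box, then $(\alpha(g_j))_j\in L\otimes V$ for one of these $L$.
\end{enumerate}
Here $\Theta_j$ is $\Theta$ in the $j$th coordinate. To see this, apply the factorization theorem \cite[Theorem~1.19]{GT12} in $H^k$. It writes $(g_j)_j$ as a product of a smooth sequence, a sequence that is highly equidistributed in a subgroup $H'$ from a finite family, and a rational sequence. Let $L$ be the image of $H'$. If the form did not vanish on $L$, the vertical character would be nontrivial on $H'\cap H_s^k$, and the average would be small.

By the inverse theorem for the Gowers norms \cite{GTZ}, $\psi_\omega$ correlates with a nilsequence on a box, for a set of $\omega$ of positive measure. There are countably many nilmanifolds, and it suffices to use countably many boxes and functions. So we can fix these data, with $\dim H$ as small as possible. If $\dim H=0$, let $X_1=X\times\{0\}$ and go to Section~\ref{SS:global}. Otherwise, vertical Fourier expansion and minimality let us take $\Phi$ as above. We get an internal family $g_\omega$ and a set $X_0$ of positive measure on which $\psi_\omega$ correlates with $\Phi(g_\omega\Gamma)$ on a fixed box $I\subset[N]$. By minimality and factorization, $\alpha(g_\omega)$ is full for almost every $\omega\in X_0$. Shrinking $X_0$, we may assume that $\alpha(g_\omega)\in\mathfrak a\otimes V_2$ holds everywhere or nowhere on it.

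For $q\in\Q_+$ with $T_q\omega\in X_0$, put $g^q_\omega(m)=g_{T_q\omega}(m/q)$. Let $\widetilde X$ be the set of all pairs $(\omega,\alpha(g_\omega^q))$. It has countable fibers over $X$. With counting measure on the fibers and the diagonal action, it is a $\sigma$-finite measure preserving system. For $\delta>0$ let
\[
\Sigma(\beta)=\big\{(\omega,\alpha(g^q_\omega))\colon\big|[\psi_\omega\overline{\Phi(g_\omega^q\Gamma)}](\beta)\big|>\delta\big\}.
\]
Then $\Sigma(r\beta)=T_r^{-1}\Sigma(\beta)$ for $r\in\N$.

The fibers of $\Sigma(\beta)$ have bounded size. Indeed, $n$ points of a fiber give $n$ nilsequences that correlate with $\psi_\omega$ on one small box. By Cauchy--Schwarz, $\gg n^2$ pairs of them correlate with each other. For such a pair, (N) gives a subspace $L\subset\mathfrak a^2$, which projects onto both factors by fullness. If $(0,v)\in L$, then $v$ annihilates $\Theta$ in every slot, so $v=0$. Thus $L$ and one frequency determine the other, and $n\ll1$.

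Lemma~\ref{L:pret} now applies to $\one_{\Sigma(\beta)}\in L^2(\widetilde X)$. Fix $\delta$ and $\beta$ so that, with $\Sigma=\Sigma(\beta)$, the function $\one_\Sigma$ is pretentious and
\[
X_0'=\{\omega\in X_0\colon(\omega,\alpha(g_\omega))\in\Sigma\}
\]
has positive measure.

\subsection{Only quadratic frequencies occur}
For suitable phases $c(\omega)$, the function
\[
\phi(\omega,m)=c(\omega)\one_{X_0'}(\omega)\one_I(m)\Phi(g_\omega(m)\Gamma)
\]
is not orthogonal to $\psi$, so it is not negligible. Hence $|\int T_xF_1\cdot T_y\phi\cdot T_zF_3|$ is bounded below for a non-null set of $t>0$, with some bounded $F_1,F_3$.

Take $t_1,\dots,t_M$ in this set. For $S\subset[M]$ let $u_S=\prod_{j\in S}(z/x)(t_j)$. To the edge $\ee=\{S,S\cup\{j\}\}$ of the cube attach $y_\ee=u_S\cdot(y/x)(t_j)$. Then $\int T_{u_S}F_1\cdot T_{y_\ee}\phi\cdot T_{u_{S\cup\{j\}}}F_3$ is bounded below in modulus. There are $M2^{M-1}$ edges and only $2^M$ vertices. So for large $M$, Lemma~\ref{L:count} yields a nonempty set $E'$ of edges for which $\int\prod_{E'}T_{y_\ee}\phi^\pm$ is bounded below in modulus.

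Let $\Sigma^r_\omega=\{\sigma\colon T_r(\omega,\sigma)\in\Sigma\}$. By (N) and pigeonholing we can fix $E'$, the signs and $L$ so that the following holds on a set of $(\mathbf t,\omega)$ that is non-null for $\E_{t_1}\cdots\E_{t_M}\int$:
\begin{equation}\label{E:rel}
(y_\ee(\mathbf t)\cdot\sigma_\ee)_{\ee\in E'}\in L\otimes V\quad\text{for some }\sigma_\ee\in\Sigma_\omega^{y_\ee(\mathbf t)} .
\end{equation}
Replace $\mathbf t$ by $\mathbf t+\mathbf r$ with $\mathbf r\in[R]^M$, where $R$ is large. By (M0) the measure of this event is unchanged. By (M3), the sets $\Sigma_\omega^{y_\ee}$ are unchanged outside sets of arbitrarily small measure. So, on a non-null set, one choice of $(\sigma_\ee)$ satisfies the relation for $\gg R^M$ values of $\mathbf r$. By the Schwartz--Zippel lemma it then satisfies it identically in $\mathbf t$. Writing $\sigma_{\ee,i}$ for the component in $\mathfrak a\otimes V_i$, we get
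\[
(y_\ee^i\,\sigma_{\ee,i})_{\ee\in E'}\in L\otimes V_i\qquad\text{identically in }\mathbf t .
\]

For $i\ne2$ the polynomials $x^i,y^i,z^i$ are linearly independent. Indeed, a relation would make $z^i-x^i$, of degree $2i-2$, proportional to $y^i$. So the $y_\ee^i$ are linearly independent, and each $\sigma_{\ee,i}$, placed alone in coordinate $\ee$, lies in $L\otimes V$. For $i=2$ we have $by_\ee^2=u_{S\cup\{j\}}^2-u_S^2$, and the $u_S^2$ are linearly independent. Altogether, for each vertex $S$, the space $L\otimes V$ contains a vector $\sigma^S$ with coordinates $\pm\sigma_\ee$ at the edges through $S$ and $0$ elsewhere.

Suppose that $s\ge2$, and let $\ee=\{S,S'\}\in E'$. By fullness there are functionals $\lambda_j\colon V\to\Q$ with $\Theta(\lambda_1\sigma_\ee,\dots,\lambda_s\sigma_\ee)\ne0$. The vectors $\lambda_1\sigma^S,\lambda_2\sigma^{S'},\dots,\lambda_s\sigma^{S'}$ lie in $L$, and $\ee$ is the only edge through both $S$ and $S'$. So $\sum\pm\Theta_\ee$ does not vanish on $L$, a contradiction. Hence $s=1$. Then $\Phi$ is a multiple of a character, $\mathfrak a=\Q$, and $\sum\pm v_\ee=0$ on $L$. It follows that $\sigma_\ee\in V_2$ for all $\ee\in E'$, so $\widetilde X\subset X\times V_2$, and that $\sum_{\ee\ni S}\pm\sigma_\ee=0$ at each vertex.

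Apply the last relation at the lower end $S$ of an edge of $E'$ whose direction $j$ is largest, and translate by $T_{u_S}$. It expresses an element of $\Sigma_\omega^{(y/x)(t_j)}$ as a signed sum of elements of bounded sets that depend only on $\omega$ and $t_1,\dots,t_{j-1}$. Fixing these $t_i$ suitably, we get a set $\Sigma'\subset\widetilde X$ of finite measure with $\E_t\langle T_{y/x}\one_\Sigma,\one_{\Sigma'}\rangle>0$. As in the proof of Lemma~\ref{L:basic}(ii), the vector $\E_tT_{y/x}\one_\Sigma$ is invariant. A level set of it is an invariant set $X_1\subset\widetilde X$ of finite positive measure. Since the translates of the graph of $\alpha(g_\omega)$ over $X_0$ cover $\widetilde X$, the set $X_1$ meets this graph in positive measure.

\subsection{From local to exact quadratic phases}\label{SS:global}
Add the point $\sigma=0$ to the empty fibers of $X_1$ and give each fiber its uniform probability measure. Then $Y=X_1\times[N]$ is an extension of our system. For a hyperreal $\alpha$ representing $\sigma\in V_2$, let
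\[
\psi'(\omega,\sigma,m)=e(\alpha m^2)\,\big[n\mapsto\psi_\omega(n)e(-\alpha n^2)\big](\beta(m)).
\]
This does not depend on the choice of $\alpha$, and it is not zero. It satisfies $\psi'(T_q(\omega,\sigma),m)=\psi'(\omega,\sigma,qm)$ for $q\in\N$.

The products $\prod_jT_{q_j}\psi'^{\,\pm}$ with $\sum\pm q_j^2=0$ are functions of $(\omega,\sigma,\beta(m))$. They generate a factor $\CP$, and by Lemma~\ref{L:pret} every function in $L^2(\CP)$ is pretentious. By the definition of $\psi'$,
\begin{equation}\label{E:proj}
\langle\psi,G\psi'\rangle=\langle\psi',G\psi'\rangle\qquad\text{for }G\in L^\infty(\CP).
\end{equation}

The compact group $\widehat\Q$ acts on sequences $(a_q)_{q\in\Q_+}$ by $a_q\mapsto e(q^2\xi)a_q$. Invariant polynomials separate orbits, so the orbit of $(T_q\psi')_q$ is $\CP$-measurable. Where this sequence is nonzero, its stabilizer is trivial. Indeed, by Poincar\'e recurrence its support contains, with any $q$, an element $q/k^j$ with $j\ge1$ for every $k\in\N$, and the squares of these generate $\Q$. A Borel section of the orbits thus gives $\Xi\colon Y\to\widehat\Q$, set to $0$ where the sequence vanishes, such that
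\[
\psi'=G_0\,e(\Xi),\qquad c_q=\Xi\circ T_q-q^2\Xi,
\]
with $G_0$ and all $c_q$ being $\CP$-measurable. It remains to remove the cocycle $c_q$.

By \eqref{E:proj}, $\psi'$ is not negligible. After extending $Y$, we may assume that $\Lambda(F_1,\psi',F_3)\neq0$ for some $F_1,F_3$. The form $\Lambda$ defines an invariant joining of three copies of $Y$. Let $\lambda$ be the law of two copies of the second coordinate that are conditionally independent given the first and third. Then $\int\psi'\otimes\overline{\psi'}\,d\lambda>0$. By Lemma~\ref{L:basic}(ii), the restriction $\CP^2$ of $\lambda$ to $\CP\otimes\CP$ is the relatively independent product over the invariant sets. Its functions are pretentious, since pretentious elements of $\CM$ form a group. We write its points as $(v,v')$.

Let $\Delta=\Xi-\Xi'$ be the difference of the two copies of $\Xi$. Take two copies $\Delta_1,\Delta_2$ of it that are conditionally independent over $\CP^2$. Then $\zeta=\Delta_1-\Delta_2$ is a quadratic variable. For $r\ne0$, the translates of $e(r\zeta)\one_{\zeta\ne0}$ are pairwise orthogonal by \eqref{E:quad}. This function is therefore orthogonal to every pretentious $G$, because $\E_t\|T_{(t+1)/t}G-G\|=0$ by (M3). So, given $\CP^2$, the law of $\zeta$ is
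\[
\rho\,\delta_0+(1-\rho)\,\mathrm{Haar},\qquad\rho=|\E(e(\Delta)|\CP^2)|^2,
\]
and $\rho$ is invariant. On the invariant set $\CR=\{\rho>0\}$, the conditional law of $\Delta$ thus has exactly one atom $S(v,v')$. By uniqueness,
\[
S\circ T_q-q^2S=c_q(v)-c_q(v').
\]
Also $G_0(v)\one_{\CR}\neq0$, since $\int\psi'\otimes\overline{\psi'}\,d\lambda>0$.

Now work in the relatively independent product of $Y$ and $\CP$ over the invariant sets of $\CP$. This is an extension of $Y$ containing $\CP^2$. On $\CR$, the function $\Xi-S$ has cocycle $c_q(v')$, which is unaffected by $T_r\times\mathrm{id}$. By Poincar\'e recurrence, $\CR$ splits into countably many invariant sets, each mapped into $\CR$ by some $T_r\times\mathrm{id}$ with $r\ne1$. On such a set let
\[
\xi=\frac{(\Xi-S)\circ(T_r\times\mathrm{id})-(\Xi-S)}{r^2-1},
\]
and let $\xi=0$ off $\CR$. This is a quadratic variable. As $\Xi\circ T_r-\Xi=(r^2-1)\Xi+c_r$, the difference $\Xi-\xi$ is $\CP^2$-measurable on $\CR$. Hence $\psi'\one_{\CR}=G\,e(\xi)$ with $G$ bounded and pretentious.

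The function $\E(\one_{\CR}|Y)$ is $\CP$-measurable, so \eqref{E:proj} gives $\langle\psi,Ge(\xi)\rangle=\int_{\CR}|\psi'|^2>0$. By Lemma~\ref{L:basic}(ii) and \eqref{E:quad}, the function $(G-\E(G|\CI))e(\xi)$ is negligible, and so it is orthogonal to $\psi$. Therefore $\psi$ is not orthogonal to $\E(G|\CI)e(\xi)$, which is $\CQ$-measurable. This proves Proposition~\ref{P:structure}, and with it Theorems~\ref{T:erg}, \ref{T:density} and \ref{T:main}.\qed

\end{document}
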